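\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[equation]{Remark}
\newtheorem{question}[equation]{Question}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Gr}{Gr}
\newcommand\Oc{\mathcal O}
\newcommand\M{\mathcal M}
\newcommand\Mb{\overline{\mathcal M}}
\newcommand\MM{\mathfrak M}
\newcommand\B{\mathcal B}
\newcommand\G{\mathcal G}
\newcommand\E{\mathcal E}
\newcommand\F{\mathcal F}
\newcommand\Lc{\mathcal L}
\newcommand\N{\mathcal N}
\newcommand\CC{\mathbb C}
\newcommand\ZZ{\mathbb Z}
\newcommand\PP{\mathbb P}
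\newcommand\DD{\mathbb D}
\newcommand\vir{\mathrm{vir}}
\newcommand\pt{\mathrm{pt}}

\begin{document}

\title[Curves with a triple point on $K3$ surfaces]{Curves with a triple point on $K3$ surfaces and the slope of $\Mb_{20}$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study rank two bundles with canonical determinant on normalizations of curves with a triple point on a $K3$ surface of genus $23$, and we determine the scheme of those having ten sections. We also prove a Petri theorem in codimension one in $\M_g$, for tensors of rank at most ten. The two results yield an effective divisor on $\Mb_{20}$ of slope less than $136/21$, and so a new proof of the recent theorem that $\Mb_{20}$ is of general type.
\end{abstract}

\maketitle

\section{Introduction}

Singular curves on $K3$ surfaces can have more general moduli than smooth ones. By Mukai's work the general curve of genus $10$ does not embed in a $K3$ surface, whereas Flamini, Knutsen, Pacienza and Sernesi \cite{FKPS} showed that it has a nodal model on one. They asked what obstructs the existence of such models in higher genus. For smooth curves every divisor in $\Mb_g$ of slope less than $6+12/(g+1)$ is an obstruction, since it has negative degree on a pencil of $K3$ sections \cite{FP}. Pencils with a fixed singular point have smaller slope. Thus a divisor that is negative on one of them can have slope below $13/2$, the slope of the canonical class.

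In this paper we construct such a divisor for $g=20$. We work over $\CC$ with the following objects:
\begin{itemize}
\item[$\MM$:] the stack of irreducible curves of genus $g$ with at most one node, with Hodge class $\lambda$ and boundary class $\delta$;
\item[$\G$:] for $g=20$, the stack of triples $(C,E,V)$, where $C\in\MM$, $E$ is a stable rank two sheaf with a symplectic form valued in $\omega_C$, and $V\subset H^0(E)$ has dimension $10$; its expected relative dimension is $2$;
\item[$\Gamma$:] the pencil of curves of genus $20$ obtained by blowing up a general pencil of hyperplane sections with a fixed triple point on a $K3$ surface $S$ of genus $23$ and Picard number one.
\end{itemize}
Our main result is the following.

\begin{theorem}\label{main}
\begin{itemize}
\item[(i)] Outside a closed subset of $\MM$ of codimension at least two, $\G$ is smooth of the expected dimension.
\item[(ii)] The restriction $\G_\Gamma$ is the reduced union of a smooth sevenfold, birational to the product of $\Gamma$ and a moduli space of sheaves on $S$, and of a $\PP^{10}$-bundle over the product of $\Gamma$ and a $K3$ surface.
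\item[(iii)] Some effective divisor of $\Mb_{20}$ has negative degree on $\Gamma$, and slope less than $136/21$. In particular $\Mb_{20}$ is of general type.
\end{itemize}
\end{theorem}

The last sentence of (iii) is not new. The space $\Mb_g$ is of general type for $g\ge 24$ by \cite{HM,EH2} and for $g=22,23$ by \cite{FJP}. The very recent preprint \cite{NBN} settles $g=19,20,21$, starting from the class of a non-abelian Brill--Noether divisor in genus $19$. We use nothing from \cite{NBN}, and we do not claim that our bound improves on its slopes. What we add is the description (ii), a Petri theorem in codimension one for all $g\geq 7$ (Theorem \ref{petri}), and a way of deriving (iii) from a single pencil. As $\Mb_{16}$ is uniruled \cite{FV}, the cases left open in the literature are $g=17,18$. Our method falls short of them; see Question \ref{q18}.

The proof of (iii) goes as follows. By (i) and Viehweg's positivity theorem, the direct image of $K_{\G/\MM}^3$ is a limit of effective classes. By (ii), its degree on $\Gamma$ is an excess intersection number on moduli spaces of sheaves on $S$, and this number is negative.

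Brill--Noether loci with canonical determinant were introduced by Mukai \cite{M1} and by Bertram and Feinberg \cite{BF}. Their relevance to slopes was pointed out by Farkas and Popa \cite{FP}. The Petri theorem on the general curve is due to Teixidor i Bigas \cite{Te}. Like hers, our proof follows a tensor along a chain of curves, an idea of Eisenbud and Harris \cite{EH1}. The extension of bundles from smooth curves to $K3$ surfaces goes back to Lazarsfeld, Voisin and Mukai; see \cite{La,Vo,ABS,Fe}.

In \S\,2 we recall the deformation theory and state the positivity criterion. The Petri theorem is proved in \S\,3, and $\G_\Gamma$ is described in \S\,4. In \S\,5 we compute the degree, prove Theorem \ref{main}, and pose two questions.

\section{Deformation theory and a positivity criterion}

A \emph{symplectic sheaf} on $C\in\MM$ is a torsion-free sheaf $E$ of rank two with a perfect alternating form $\wedge$ valued in $\omega_C$. Then $\chi(E)=0$. Let $\B\to\MM$ be the stack of stable symplectic sheaves. This morphism is smooth at locally free sheaves. At the other points there are local coordinates on $\B$, including the entries of a $2\times2$ matrix, such that the smoothing parameter of the node is the determinant of this matrix, and the non-locally-free locus is where the matrix vanishes \cite{Fa}. So $\B$ is smooth of dimension $6g-6$, and its restriction to a curve transverse to the boundary is smooth.

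We recall the construction in \cite{M1}. Pull back to the smooth locus $\MM'$ of the universal curve, and let $D$ be a large multiple of the marked point. Then $\Lambda_1=\pi_*E(D)$ and $\Lambda_2=\pi_*(E/E(-D))$ are Lagrangian subbundles of $\pi_*(E(D)/E(-D))$, meeting fibrewise in $H^0(E)$. For $g=20$ we get
\begin{equation}\label{lagr}
\G=\Gr(10,\Lambda_1)\cap\Gr(10,\Lambda_2)
\end{equation}
inside the isotropic Grassmannian. This defines a class $[\G]^{\vir}$ of relative dimension $2$, compatible with base change. Near a point of $\B$, the complex $R\pi_*E$ is given by a symmetric matrix $A$ of size $h^0(E)$ that vanishes at the point, and $\G$ is defined by $AV=0$.

An element $T\in\Sym^2H^0(E)$ is a section of $E\boxtimes E$ over the smooth locus. Let $\mu_0(T)$ be its restriction to the diagonal. If $\mu_0(T)=0$, the first derivative along the diagonal is a quadratic differential $\mu_1(T)$. Locally, $\mu_1(s\cdot s')=s\wedge ds'+s'\wedge ds$. Regluing $E$ at a smooth point by a traceless endomorphism with a simple pole pairs with $T$, through $dA$, by evaluating $\mu_0(T)$. A Schiffer variation evaluates $\mu_1(T)$ in the same way. Hence:
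\begin{equation}\label{ann}
\text{if $T$ annihilates the image of $dA$, then $\mu_0(T)=0$ and $\mu_1(T)=0$.}
\end{equation}
The conclusion $\mu_0(T)=0$ remains valid after any base change.

Let $g=20$. Let $\MM^\circ\subset\MM$ be the open set of curves with no torsion-free sheaf of rank one having $\chi=0$ and $h^0\geq5$. Over $\MM^\circ$ a semistable sheaf with $\chi=0$ and ten sections is stable, and a symplectic form extends, after rescaling, to a stable limit. So $\G$ is proper over $\MM^\circ$. Put
\[
v=c_1(V^\vee),\qquad K=3v+7\lambda-\delta .
\]

\begin{proposition}\label{crit}
Let $U\subset\MM^\circ$ be open, with complement of codimension at least two in $\MM$. Suppose that at each point of $\G_U$ one has $h^0(E)=10$ and $\ker\mu_0\cap\ker\mu_1=0$. Then $\G_U$ is smooth of dimension $59$, and $v^2\cdot[\G_C]^{\vir}\geq0$ for all $C\in\MM^\circ$.

Moreover, let $\Gamma$ be a complete curve in $\MM^\circ$ that lifts to $\MM'$. If $K^3\cdot[\G_\Gamma]^{\vir}<0$, then some effective divisor on $\MM$ has negative degree on $\Gamma$.
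\end{proposition}

\begin{proof}
By \eqref{ann}, $A$ is a submersion, also when restricted to the non-locally-free locus. So $\G_U$ is smooth, with conormal bundle $\Sym^2V$, and that locus has codimension $4$ in it. Put $c=c_2(E)-c_1(E)^2/4$. Since $R\pi_*E=V-V^\vee$, Grothendieck--Riemann--Roch gives
\[
-2v=c_1(R\pi_*E)=-\pi_*c+\delta/4-\lambda,\qquad c_1(\pi_*\Sym^2E)=3\lambda-4\pi_*c .
\]
Thus $K_{\G/\MM}=(7\lambda-\delta-8v)+11v=K$. The class $2v$ is the theta class, which is relatively ample \cite[\S\,8.1]{HL}. The inequality for $v^2$ follows by specialization from $U$.

We may remove from $U$ the curves with automorphisms and pass to coarse spaces, getting a projective morphism $f:\G_U\to U$ of smooth varieties. The components that do not dominate $U$ contribute an effective class to $f_*K^3$. For the others, $f_*\Oc(mK)$ is weakly positive \cite[Theorem III]{Vi}. So its first Chern class $\frac{m^3}{6}f_*K^3+O(m^2)$ is a limit of effective classes in $\Pic(U)_{\mathbb Q}=\mathbb Q\lambda\oplus\mathbb Q\delta$, and therefore so is $f_*K^3=a\lambda-b\delta$.

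The direct image of $K^3\cap[\G]^{\vir}$ agrees with $a\lambda-b\delta$ outside codimension two, hence over all of $\MM^\circ$. So $(a\lambda-b\delta)\cdot\Gamma<0$, and a nearby effective class is negative on $\Gamma$ too.
\end{proof}

\section{A Petri theorem in codimension one}

Call a symmetric tensor $T\neq0$ \emph{special} if it has rank at most $10$ and $\mu_0(T)=\mu_1(T)=0$.

\begin{theorem}\label{petri}
For $g\geq7$, the curves in $\MM$ having a stable symplectic sheaf with a special tensor lie in a closed subset of codimension at least two.
\end{theorem}

We first work on a smooth curve $Z$ of genus $h$ with $n$ punctures. Let $E=\mathbb L\otimes K_Z^{1/2}$, where $\mathbb L$ is an $SU(2)$ local system on the punctured curve. Near a puncture $P$ a section is $s=\sum s_\alpha z^\alpha(dz/z)^{1/2}$, with $\alpha\in\pm w+\ZZ$ and $s_\alpha$ in the corresponding eigenspace of the monodromy. Put
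\[
\ord_Ps=\min\{\alpha:s_\alpha\ne0\},\qquad \ord_PT=\min\{\alpha+\beta:T_{\alpha\beta}\neq0\}.
\]
In the two lemmas all sections have finite orders. As $\log|s|$ is subharmonic,
\begin{equation}\label{basic}
\textstyle\sum_P\ord_Ps+\#\{\text{zeros of }s\}\le h-1+n/2,
\end{equation}
with equality exactly when $s$ spans a flat subbundle. In a basis with independent leading terms at $P$, the order of $T$ is the least order of one of its terms. Such a basis can be chosen for two punctures at once.

\begin{lemma}\label{ends}
There is no special $T$ in either of the following cases:
\begin{itemize}
\item[(a)] $Z$ has genus $1$ or $2$, or is non-hyperelliptic of genus $3$; there is one puncture $P$; and $\ord_PT\geq0$;
\item[(b)] $Z$ is elliptic with punctures $P,p,q$; the sections occurring in $T$ have order $\geq0$ at $p$ and $q$; and $\ord_PT>0$.
\end{itemize}
\end{lemma}

\begin{proof}
Among the sections occurring in $T$, let $W$ be the space of those with $\ord_P\geq\frac12\ord_PT$. For a suitable basis $u_i$ of $W$ we have $T=\sum u_i\cdot t_i$ with $\ord_Pu_i+\ord_Pt_i\geq\ord_PT$.

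Suppose $u$ and $fu$ lie in $W$, with $f$ nonconstant. Then a general $(f-c)u$ has at least $\deg f$ zeros, against \eqref{basic}. So $\wedge$ kills no nonzero decomposable element of $\Lambda^2W$. It takes values in $H^0(K_Z)$ in case (a), and in $H^0(K_Z(p+q))$ in case (b). Hence $\dim W\leq2$, unless $h=3$ and $\Lambda^2W\cong H^0(K_Z)$.

If $\dim W=1$, then $\mu_0(T)\ne0$. If $\dim W=2$, then $\mu_0(T)=0$ gives $t_1=fu_2$ and $t_2=-fu_1$. Now $\mu_1(T)=2(u_1\wedge u_2)df$, so $f$ is constant and $T=0$.

If $\dim W=3$, put $\omega_k=u_i\wedge u_j$ for cyclic $(i,j,k)$. The $u_i$ generate $E$ away from $P$. By the Koszul sequence $t_i=f_ju_k-f_ku_j$, with the $f_k$ regular away from $P$, and $\mu_1(T)$ is a nonzero multiple of $\sum\omega_kdf_k$. The forms $u_i\wedge t_i=-f_j\omega_j-f_k\omega_k$ are holomorphic, so each $f_k\omega_k$ is. If $f_k$ is nonconstant, $\omega_k$ must vanish to order at least $3$ at $P$. This happens for at most one $k$. Then $\mu_1(T)=0$ forces all $f_k$ to be constant, and $T=0$.
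\end{proof}

\begin{lemma}\label{bridge}
Let $Z$ be elliptic with punctures $P,P'$. If $P-P'$ lies outside a countable set depending only on $Z$, there is no special $T$ with $\ord_PT>0$ and $\ord_{P'}T\geq0$.
\end{lemma}

\begin{proof}
We assume that $P-P'$ is not torsion.

\emph{The reducible case.} Decompose $T$ according to a flat splitting of $\mathbb L$. A section of a summand has $\ord_P+\ord_{P'}=1-\#\{\text{zeros}\}$. So every term of $T$ contains a section without zeros, and each summand has at most one of these up to scalars. Each component of $T$ is thus of the form $u\otimes t+t'\otimes u'$. After dividing by $u\otimes u'$, we see that it cannot vanish twice on the diagonal unless it is zero.

\emph{Normal form in the irreducible case.} We can choose $c\in\{0,\frac12\}$ so that the exponents are $n+\frac12\pm\epsilon$ at $P$ and $n\pm\epsilon'$ at $P'$, for $n\in c+\ZZ$, where
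\[
\epsilon,\epsilon'\geq0,\qquad \epsilon+\epsilon'\leq\tfrac12,\qquad\epsilon'<\tfrac12 .
\]
Call $n$ the \emph{level}. Let $\ell$ be the eigenline at $P$ corresponding to $+\epsilon$; if the monodromy is central, choose any splitting.

The sections of levels at least $(n,-n)$ at $(P,P')$ define a bundle $\E_n$ of degree $1$ on $Z$. A line subbundle of positive degree would give equality in \eqref{basic}. So $\E_n$ is stable, and has a unique section $s_n$ up to scalars, which vanishes nowhere. Complete $s_n,s_{n+1}$ to a basis of $H^0(\E_n(P'))$ by a section $r_n$. Counting dimensions, the $s_n$ and $r_n$ form a basis of all sections, adapted to both level filtrations.

For $n\neq m$, the wedge $s_n\wedge s_m$ is a nonzero section of $\Oc(P'+(n+m)(P'-P))$. Hence the leading vectors of $s_n$ and $s_m$ at $P$ are parallel if and only if $n+m=-1$.

By hypothesis $T$ has level $\geq0$ at $P'$ and level $\geq-1$ at $P$, and its terms of level $-1$ at $P$ have leading part in $\ell\otimes\ell$. The levels allow only the terms $s_ns_{-n}$, $s_ns_{-1-n}$ and $s_nr_{-1-n}$. The condition on $\ell$ then excludes the third kind and leaves at most one term of the second kind. That term vanishes because $\mu_0(T)=0$. Therefore
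\[
T=\textstyle\sum_{n\geq0}c_n\,s_n\cdot s_{-n},\qquad\text{with at most five $c_n\ne0$.}
\]

\emph{Five linear conditions.} Take $P'$ as the origin and use Weierstrass functions. Let $\E$ be the stable bundle with determinant $\Oc(P')$. Let $N_u$ be the flat line bundle with the multipliers of $\sigma(z-u)/\sigma(z)$, and let $\Psi_u$ span $H^0(\E\otimes N_u)$. As above, $\Psi_u(0)$ and $\Psi_{u'}(0)$ are parallel exactly when $u'=\pm u$. So we may normalize $\Psi_u(0)=(1,\wp(u))$.

Using a projective connection on $\E$, set
\[
\kappa(u)=\Psi_u\wedge\Psi_{-u},\qquad m(u)=\Psi_u\wedge\nabla\Psi_{-u}+\Psi_{-u}\wedge\nabla\Psi_u .
\]
Both lie in $H^0(\Oc(P'))=\CC$, and have poles of order at most $4$, only at periods. Adding a period $\omega$ to $u$ multiplies $\Psi_u$ by $e^{-\eta(\omega)z}$. So $\kappa$ is a nonzero multiple of $\wp'$. Likewise $m-2\zeta\kappa$ is even and elliptic, hence a combination of $1,\wp,\wp^2$.

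Up to a common local factor, $s_n=\varphi^n\Psi_{-nP}$ with $\varphi=\sigma(z-P)/\sigma(z)$. Thus
\[
\mu_1(T)=\textstyle\sum c_n\bigl(m(-nP)-2n\kappa(-nP)\varphi'/\varphi\bigr).
\]
Together with $\mu_0(T)(0)=0$, its vanishing says that the values at the points $nP$ of
\[
u^4\,(1,\ \wp,\ \wp^2,\ u\wp',\ \zeta\wp')
\]
are linearly dependent; the factor $u^4$ covers the case $n=0$. Now
\[
u\wp'+2\wp=\tfrac{g_2}{5}u^2+\tfrac{3g_3}{14}u^4+\cdots,\qquad
\zeta\wp'+2\wp^2=\tfrac{g_2}{3}+\tfrac{3g_3}{10}u^2+\tfrac{g_2^2}{84}u^4+\cdots .
\]
The coefficients of $u^2$ and $u^4$ here have determinant $(g_2^3-27g_3^2)/420\neq0$. So our five even functions are independent modulo $u^{10}$. For five distinct $n\geq0$, the determinant of their values at the points $nP$ is then a nonzero function of $P$, because its leading term is a Vandermonde determinant in the $n^2$. We exclude the zeros of these countably many functions.
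\end{proof}

\begin{proof}[Proof of Theorem \ref{petri}]
The locus is constructible. Suppose that it contains the general point of a prime divisor $B\subset\Mb_g$. A \emph{good chain} is a chain $Z_0\cup Z_1\cup\dots\cup Z_m\cup Y$, where $Z_0$ is elliptic, $Z_1,\dots,Z_m$ with their nodes are as in Lemma \ref{bridge}, and $Y$ with its node is as in Lemma \ref{ends}.

\emph{Step 1: if $B\ne\Delta_0$, then $B$ contains a good chain.} Suppose not, and write $B=a\lambda-\sum b_i\delta_i$, with $a>0$. Attach a fixed very general chain of elliptic curves to the members of $\Mb_{2,1}$. The pullback $a\lambda-b_0\delta_0-b_1\delta_1+b_2\psi$ of $B$ is then supported on $\Delta_0$. Since $10\lambda=\delta_0+2\delta_1$, we get $b_2=0$ and $b_1=a/5$.

Next, move one node along the third component of a very general elliptic chain. This curve is not contained in $B$, so $b_2+b_3-b_1\geq0$, whence $b_3>0$. Finally, move the point of attachment along a non-hyperelliptic tail of genus $3$. This gives a curve of good chains on which $B$ has degree $4b_3>0$, a contradiction.

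\emph{Step 2: unitary models.} If $B\neq\Delta_0$, the Narasimhan--Seshadri theorem gives curves $C_i$ tending to a good chain, with special tensors $T_i$ for bundles $\mathbb L_i\otimes K^{1/2}$.

If $B=\Delta_0$, pass to the normalization, with points $p,q$ over the node. A sheaf that is not locally free comes from a stable bundle of determinant $K$. A stable bundle pulls back to a semistable bundle of determinant $K(p+q)$: a line subbundle of degree $\geq g$ would give a subsheaf with $\chi\geq0$. We replace this bundle by its graded object, and $T$ by a nonzero limit. Then we let the pointed curve tend to a good chain with $Y$ as in Lemma \ref{ends}(b).

In both cases, passing to a subsequence, the local systems converge on every punctured component.

\emph{Step 3: limits of sections.} Fix a smooth metric on the relative logarithmic dualizing sheaf of the versal family. For a section $s\ne0$ on $C_i$, the measure $dd^c\log|s|$ has uniformly bounded total variation. Testing it against truncations of $u=\log|s|$ gives $\int_{|u-c|<k}|du|^2=O(k)$, uniformly in $i$, $s$ and $c$. This bound is conformally invariant. By the Poincar\'e--Sobolev inequality, $u$ minus a suitable constant is locally bounded in $L^1$ on any given punctured component $Z$. By subharmonicity, rescaled sections subconverge on $Z$ to nonzero limits.

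Apply this to a basis of the sections occurring in $T_i$ that is orthonormal on a fixed disc of $Z$. After rescaling, $T_i$ converges to a special tensor $T_Z$.

\emph{Step 4: convexity.} On a neck of $C_i$, the mean of $|T_i|^2$ over the torus $|z_1|=|z_2|=r$ is $\sum|T_{\alpha\beta}|^2r^{2(\alpha+\beta)}$. Its logarithm is convex in $\log r$. Comparing the slopes near the two ends of the neck and passing to the limit, we find
\[
\ord_PT_Z+\ord_PT_{Z'}\geq0\qquad\text{at each node }P=Z\cap Z'.
\]
The same inequality for single sections shows that all orders are finite.

Let $Z$ be the first component with order $\geq0$ at its outgoing node, or $Z=Y$ if there is none. If $Z=Z_0$, we contradict Lemma \ref{ends}. Otherwise $T_Z$ has positive order at its incoming node, and we contradict Lemma \ref{bridge} or Lemma \ref{ends}.
\end{proof}

\begin{corollary}\label{eleven}
For $g=20$, the curves in $\MM$ having a stable symplectic sheaf with $h^0\geq11$ also lie in codimension at least two.
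\end{corollary}

\begin{proof}
Otherwise some stratum $\{h^0=h\}\subset\B$ with $h\geq11$ has a component whose image has dimension at least $56$. At its general point $dA$ has rank at most $114-56=58$. The tensors of rank $\le10$ have codimension $\binom{h-9}{2}<\binom{h+1}{2}-58$. So \eqref{ann} produces a special tensor, against Theorem \ref{petri}.
\end{proof}

\section{Curves with a triple point}

Let $\Pic S=\ZZ H$ with $H^2=44$. Fix $x\in S$, with ideal $\mathfrak m$, and let $\pi:\widetilde S\to S$ be the blow-up at $x$, with exceptional curve $e$. By \cite{Kn}, subschemes of length at most $12$ impose independent conditions on $|H|$. Hence $H-3e$ is very ample, and its members containing $e$ have codimension $4$. A general pencil $\Gamma\subset|H-3e|$ therefore lies in $\MM$ and is transverse to the boundary. It lifts to $\MM'$ through any of its $35$ base points. The usual formulas give
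\begin{equation}\label{numbers}
\lambda\cdot\Gamma=21,\qquad\delta\cdot\Gamma=24+36+76=136 .
\end{equation}

We use the following form of Mukai's inequality (see \cite{La,Yo}). If $G$ is a slope-stable sheaf of rank $r$ with $c_1=H$, or a torsion-free sheaf of rank one on a curve of $|H|$ (then $r=0$), we have
\begin{equation}\label{mukai}
r(\chi(G)-r)\leq23,\qquad (r+h^1(G))(h^0(G)-r)\leq23 .
\end{equation}
For $r=0$ and $\chi\leq0$ this gives $h^0\leq4$, so $\Gamma\subset\MM^\circ$. For $r\in\{2,7\}$ and $h^0\geq10$ it gives $h^1=0$. Applied to subsheaves of colength one, it also shows that such a $G$ is globally generated.

Let $M$ and $M'$ be the moduli spaces of stable sheaves of rank two with $c_1=H$ and $\chi=12$, respectively $\chi=13$. Then $M'$ is a $K3$ surface of vector bundles, and $M$ is a smooth irreducible sixfold \cite{M2,HL}. The non-locally-free sheaves in $M$ are the subsheaves of colength one of bundles $F'\in M'$. They form a divisor $\partial$, which is a $\PP^1$-bundle over $S\times M'$. Let $R\subset\partial$ be its fibre over $x$.

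Let $\widetilde M$ parametrize the kernels $G$ of the surjections $F\to F/\mathfrak mF\to\CC^2$, for $F\in M$. Near $R$ the universal fibre $F/\mathfrak mF$ is the cokernel of the map $\Oc\to\Oc^3$ given by equations of $R$. So $\widetilde M$ is the blow-up of $M$ along $R$. Each $G\in\widetilde M$ has $h^0=10$ and needs four generators at $x$. There are three kinds:
\begin{itemize}
\item[(A)] $G=\mathfrak mF$ with $F\in M$ locally free;
\item[(B)] $G\subset F'\in M'$ with $G_x=\Oc\oplus\mathfrak m^2$;
\item[(C)] $G=\pi_*\ker(F'(-e)\to\CC_y)$ with $F'\in M'$ and $y\in\widetilde S$.
\end{itemize}

Let $\PP\to M'$ be the bundle of hyperplanes in $V'=H^0(\mathfrak mF')\cong\CC^{11}$. The sheaves of kind (C) form the bundle $\DD\to M'$ with fibre the threefold $\PP(F'(-e))$. Since they are globally generated, $G\mapsto H^0(G)$ embeds $\DD$ in $\PP$.

\begin{lemma}\label{split}
Let $\Lc$ be torsion-free of rank $10$, with $c_1=2H$ and $\chi\geq20$. Assume that its nonzero torsion-free quotients have positive degree. Then $\Lc$ has a saturated subsheaf $\Lc_1$ of rank at most $3$ such that $\Lc_1$ and $\Lc/\Lc_1$ are stable with $c_1=H$.

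If the rank is $3$, then $\chi(\Lc)=20$. In that case, let $W\subset H^0(\Lc)$ have dimension $10$ and meet $H^0(\Lc_1)$ in dimension $i$. Then $\Lc/W\Oc_S$ is locally generated by $3+i$ elements.
\end{lemma}

\begin{proof}
The Mukai vector of $\Lc$ has square at most $176-200$, so $\Lc$ is not stable. Take a saturated subsheaf $\Lc_1$ of positive degree and least rank. Its rank is at most $5$, and both it and $\Lc_2=\Lc/\Lc_1$ are stable with $c_1=H$. By \eqref{mukai}, rank $4$ or $5$ gives $\chi(\Lc)\leq18$, and rank $3$ forces $\chi(\Lc_1)=\chi(\Lc_2)=10$. Then $\Lc_2$ is generated by its ten sections, among which the image of $W$ has codimension $i$.
\end{proof}

\begin{lemma}\label{quadrics}
Let $G$ be stable of rank two with $c_1=H$, needing four generators at $x$. Let $V\subset H^0(G)$ be a generating subspace of dimension $10$, and let $G^2$ be $\Sym^2G$ modulo torsion. Then $V\otimes H^0(G)\to H^0(G^2)$ is onto.
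\end{lemma}

\begin{proof}
Let $N=\ker(V\otimes\Oc_S\to G)$, a stable bundle. Suppose that $0\neq\eta\in H^0(G^2)^\vee=\Ext^2(G^2,\Oc_S)$ kills the image. Pulled back to $G\otimes G$, it is a nonzero element of $H^1(N\otimes G)^\vee=\Ext^1(G,N^\vee)$. The resulting extension $0\to N^\vee\to\Lc\to G\to0$ satisfies the hypotheses of Lemma \ref{split}. By stability, $\Lc_1\to G$ has cokernel of finite length.

If $\Lc_1$ has rank two, the extension splits over $\Lc_1$. It then splits over $G$, since $N^\vee$ is locally free. So $\Lc_1$ has rank three, and $\Lc_1\cap N^\vee$ has rank one and degree at most $0$. Thus $i\leq1$ for $W=V^\vee$, and $\Lc/V^\vee\Oc_S$ needs at most four generators at $x$.

On the other hand this sheaf is an extension of $G$ by $\mathcal T=\mathcal Ext^1(G,\Oc_S)$. Its class at $x$ is the germ of $\eta$ in $\mathcal Ext^2(G\otimes G,\Oc_S)=\mathcal Ext^1(G,\mathcal T)$. This germ is zero because $\mathcal Ext^2(G^2,\Oc_S)=0$. So the stalk is $G_x\oplus\mathcal T_x$, which needs $4+2$ generators, a contradiction.
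\end{proof}

\begin{proposition}\label{extend}
Let $(C,E,V)\in\G_\Gamma$. Either $V=H^0(G)$ for some $G$ of kind \textup{(A)} or \textup{(B)}, or $V$ is a hyperplane in $H^0(\mathfrak mF')$ for some $F'\in M'$. The identification is induced by a symplectic isomorphism at the generic point of $C$, and the sheaf on $S$ is unique.
\end{proposition}

\begin{proof}
Let $X=\pi(C)$ and $\E=\pi_*E$. The sheaf $\E$ needs six generators at $x$. Write $\mathcal A^*=\mathcal Ext^1(\mathcal A,\Oc_S)$, so that $\E^*\cong\E$. Rank one subsheaves of $\E$ have at most four sections, so $V$ generates a subsheaf $\E'$ of finite colength. Dualizing the evaluation sequence gives
\[
0\to V^\vee\otimes\Oc_S\to\Lc\to\E'^*\to0,\qquad\chi(\Lc)=20+\operatorname{length}(\E/\E').
\]
The bundle $\Lc$ is generically generated and $H^0(\Lc^\vee)=0$, so Lemma \ref{split} applies.

Suppose $\Lc_1$ has rank $3$. Then $\E'=\E$, and the six generators force $i=3$. So $\Lc_1/\Oc_S^3$ is a rank one subsheaf of $\E$ with $\chi=4$, against stability. Hence $\Lc_1$ has rank $r\le2$.

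The image of $\Lc_1$ in $\E'^*$ is nonzero. If it had rank one, the kernel would be a reflexive subsheaf of degree zero of $V^\vee\otimes\Oc_S$, hence a trivial summand. Dualizing, $\E'$ would have a rank one subsheaf with $10-r\geq8$ sections, which is impossible. Therefore $F=\Lc_1$ has rank two and $F|_X\subset\E'^*$. Dually, $\E'\subset F|_X$. By \eqref{mukai} we have $\chi(F)\geq10$ and $H^1(F^\vee)=0$, so $V\subset H^0(F)$. The bundle $F$ is unique, since any such $F$ lifts to $\Lc$ as its maximal destabilizing subsheaf.

The subsheaf $G\subset F$ generated by $V$ is stable with $c_1=H$ and $\chi\geq10$. So $F/G$ has length at most $3$, and its Fitting ideal $I$ has colength at most $6$. The form on $E$ gives a nonzero map $I(H)\to\pi_*\omega_C\subset\omega_X$. Since $H^1(I(H))=0$, this map lifts to $\Oc_S(H)$. Thus the form is a constant multiple of the determinant of $F$. As $\pi_*\omega_C=\mathfrak m^2\omega_X$, we get $I\subset\mathfrak m^2$. So either $G\subset\mathfrak mF$ or $F/G\cong\Oc/\mathfrak m^2$, which gives the stated cases.
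\end{proof}

Conversely, such a $V$ determines $E$ as a self-dual lattice containing $V\Oc_C$. Away from kind (C), $V$ generates a bundle on $\widetilde S$ with determinant $H-2e$, and $E$ is its restriction to $C$. Then $h^0(E)=10$ for kinds (A) and (B), while $h^0(F'(-e)|_C)=11$.

For kind (C) with $y\notin C$, we have $E=F'(-e)|_C$. If $y\in C$, the sheaf $V\Oc_C$ has colength two in its dual, and the possible $E$ form a $\PP^1$, also when $y$ is a node. One of them is $F'(-e)|_C$, and the others have $h^0=10$.

We also note that
\begin{equation}\label{two}
\text{a rank one subsheaf of $E$ contains at most a plane of $V$.}
\end{equation}
Indeed, three such sections have wedges in $H^0(\Oc_S(H-X))=\CC$. So two independent combinations of them are generically proportional on $S$, against the stability of $F$. By \eqref{two} and \eqref{mukai}, all the sheaves $E$ just listed are stable.

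Let $Q=\ker(\Sym^2V\to H^0(G^2))$ on $\widetilde M$, and let $Q'\subset\Sym^2V'$ be the analogous kernel on $M'$. These are the kernels of $\mu_0$, because $H^0(\Sym^2F(-H))=0$ for a stable bundle $F$.

\begin{proposition}\label{scheme}
$Q$ and $Q'$ are bundles of ranks $4$ and $11$. The scheme $\G_\Gamma$ is the reduced union of $\PP\times\Gamma$ and a smooth sevenfold $\N$ birational to $\widetilde M\times\Gamma$. The scheme-theoretic intersection of the two is $\DD\times\Gamma$.
\end{proposition}

\begin{proof}
For $G\in\widetilde M$ one has $\chi(G^2)=51$, and $\chi((\mathfrak mF')^2)=55$. So Lemma \ref{quadrics} gives $\dim Q\leq4$ and $\dim Q'\leq11$.

Away from the locus $y\in C$, restriction defines an injective morphism from $\widetilde M\times\Gamma$ to $\G_\Gamma$. Let $\N$ be the closure of its image; it contains $\DD\times\Gamma$. Where $h^0=10$, the scheme $\G_\Gamma$ is cut out by $55$ equations in the smooth $58$-fold $\B_\Gamma$. By \eqref{ann} its tangent space has dimension at most $3+\dim Q$. Hence $\dim Q=4$ on an open set, and therefore everywhere. It also follows that $\G_\Gamma$ is smooth at those points of $\N$ where $h^0=10$.

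Similarly, along $M'\times\Gamma\subset\B_\Gamma$ the $11\times11$ matrix $A$ vanishes, so $dA$ has rank exactly $55$ and $\dim Q'=11$.

We claim that $\DD$ is the base scheme of the quadrics $Q'$ in $\PP$. At a point of $\DD$ the singular quadrics form $Q$, so the differentials of $Q'$ span the $7$-dimensional conormal space. A hyperplane generating $\mathfrak mF'$ is not a base point, by Lemma \ref{quadrics}. The remaining hyperplanes lie in the space $\PP(\mathfrak mF'/\mathfrak m^2F')\cong\PP^3$, which meets $\DD$ in a quadric surface. This $\PP^3$ is not in the base scheme, as that coincides with $\DD$ near $\DD$. So it contains no further base point, and the claim follows.

Near $\PP\times\Gamma$, the equations of $\G_\Gamma$ are $A=z\phi^2$, where $\phi$ is an equation of $V\subset V'$ and $z$ is an auxiliary coordinate. We solve $55$ of them for the coordinates normal to $M'\times\Gamma$. The other eleven become
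\begin{equation}\label{local}
z\,\bigl(q_i(\phi)+O(z)\bigr)=0,\qquad q_1,\dots,q_{11}\text{ a basis of }Q'.
\end{equation}
The second factors define a scheme that meets $\{z=0\}=\PP\times\Gamma$ in $\DD\times\Gamma$. Its tangent spaces there have dimension at most $7$, and it contains $\N$. So it equals $\N$ near $\DD\times\Gamma$, and is smooth.

The only points not yet accounted for lie on the lines over kind (C) with $y\in C$. These lines meet $\DD\times\Gamma$ and are not contained in $\PP\times\Gamma$, so they lie in $\N$.
\end{proof}

We normalize the twisted universal sheaves $\F$ and $\F'$ so that their first Chern class is $H$. Let $\xi=c_1(V'/V)$ on $\PP$. Let $L=c_1(V^\vee)$ on $\widetilde M$ and on $\PP$, and let $t$ be the class of a point of $\Gamma$. Put $c_i=c_i(Q^\vee)$ and $c_i'=c_i(Q'^\vee)$, and define
\begin{gather*}
I_1=\int_{\widetilde M}c_3L^3,\qquad
I_2=\int_{\PP}\bigl((2\xi)^9+c_1'(2\xi)^8+c_2'(2\xi)^7\bigr)L^3,\\
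I_3=\int_{\DD}\bigl(4\xi^2+2\xi c_1+c_2\bigr)L^3 .
\end{gather*}

\begin{corollary}\label{formula}
$K^3\cdot[\G_\Gamma]^{\vir}=-108\,v^2\cdot[\G_C]^{\vir}-27(I_1+I_2-I_3)$.
\end{corollary}

\begin{proof}
The relative dualizing class of the pencil is $H-2e+t$. So on $\PP\times\Gamma$ the tautological bundles of $\G_\Gamma$ are $V(t/2)$ and $Q'(t)$.

The same holds for $V$ and $Q$ on a common resolution of $\N$ and $\widetilde M\times\Gamma$. To see this, let $a_1\leq\dots\leq a_{10}$ be the exponents relating the two lattices $V$ along a prime divisor. The wedge product is integral on both lattices. So \eqref{two} gives $a_1+a_3\geq0\geq a_8+a_{10}$, and all $a_i$ vanish. Thus $v=L-5t$, and $K=3L-4t$ by \eqref{numbers}.

In \eqref{lagr}, blow up $\Gr(10,\Lambda_1)$ along $\PP\times\Gamma$. By \eqref{local} the residual scheme is $\N$, and the normal bundle of $\DD\times\Gamma$ in $\N$ is $\Oc(-2\xi-t)$. The residual intersection formula \cite[\S\,9.2]{Fu} gives
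\begin{multline*}
[\G_\Gamma]^{\vir}=c_{10}\bigl(Q'^\vee(-t)-\Oc(-2\xi-t)\bigr)\cap[\PP\times\Gamma]\\
+c_4\bigl(Q^\vee(-t-\DD\times\Gamma)\bigr)\cap[\N].
\end{multline*}
Here the first excess class is read off from \eqref{local}. For the second, $Q(t)$ is a subbundle of the conormal bundle of $\Gr(10,\Lambda_2)$, generically dual to the excess bundle, and the blow-up twists it by the exceptional divisor.

Let $p(z)=\sum c_iz^{4-i}$ and $p'(z)=\sum c'_iz^{11-i}$, and write $p[\,\cdot\,,\cdot\,]$ for divided differences. The formula becomes
\[
p(-t)\,[\N]+p'[2\xi,-t]\,[\PP\times\Gamma]-p[2\xi,-t]\,[\DD\times\Gamma].
\]
Its part independent of $t$, paired with $L^2$, is $v^2\cdot[\G_C]^{\vir}$. The coefficient of $-t$, paired with $L^3$, is $I_1+I_2-I_3$. Now multiply by $(3L-4t)^3$.
\end{proof}

\section{The slope of $\Mb_{20}$}

\begin{proposition}\label{values}
$I_1=27267$, $I_2=31616$ and $I_3=23513$.
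\end{proposition}

\begin{proof}
Let $\pt$ and $\pt'$ be the point classes of $S$ and $M'$. By \cite{M2},
\[
c:=c_2(\F'(-H/2))=2\pt+c^{1,1}+2\pt',
\]
and $c^{1,1}$ defines an isometry of the second rational cohomology groups. Put $a'=\frac12\int_SHc^{1,1}$. Then $a'^2=11\pt'$ and $\int c^2=30$. Riemann--Roch gives
\[
\ch V'=11-a'-\tfrac{21}{2}\pt',\qquad\ch Q'=11-4a'-3\pt'.
\]
On a projective bundle $\PP(\F')$ we write $h$ for the tautological quotient class normalized by $h^2=-c$.

\smallskip
\emph{The integral $I_2$.} Here $L=a'+\xi$, $c_1'=4a'$ and $c_2'=91\pt'$. The classes $\xi^{10},\xi^{11},\xi^{12}$ push forward to $1,-a',-5\pt'$. So
\[
I_2=512\cdot(-5)+256\cdot88+128\cdot91=31616 .
\]

\emph{The integral $I_3$.} On $\DD$ we have $\xi=h+D$, with $D=H/2-e$. The pairing $\int_{\DD}L^3\alpha\beta$ is given by
\[
\begin{array}{c|rrrr}
 &a'&D&e&h\\\hline
a'&308&649&66&231\\
D& &310&31&237\\
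e& & &-31&27\\
h& & & &-162
\end{array}
\]
and $L^3\pt'=28$, $L^3\pt=31$. In $K$-theory $Q^\vee=Q'^\vee-N_{\DD/\PP}(-2\xi)$, where $N_{\DD/\PP}=V'^\vee(\xi)-\Oc-\Oc(2h)-T_{\widetilde S}$. Hence
\[
c_1=3L+2h-e,\qquad\ch_2Q=\tfrac{15}2\pt'+a'\xi+\tfrac12\xi^2+2e\xi-\tfrac{11}2\pt .
\]
Paired with $L^3$, the classes $\xi^2$, $\xi c_1$, $c_1^2$, $\ch_2Q$ give $622$, $4598$, $26351$, $2693/2$. Thus
\[
I_3=2488+9196+11829=23513 .
\]

\emph{The class of $Q$.} Let $J\subset\widetilde M$ be the exceptional divisor, $W$ the bundle with fibre $H^0(F)$, and $\mathcal R$ the bundle with fibre $F/G$. Then $\F_x=\mathcal R+\tau$ with $\tau=\Oc_J(h+J)$, and $V=W-\mathcal R$. Moreover $G/\mathfrak mG=2\mathcal R+\tau$. The local forms (A)--(C) give an exact sequence
\[
0\to\Lambda^2\mathcal R\otimes\mathfrak m/\mathfrak m^2\to\mathcal R\otimes G/\mathfrak mG\to\Sym^2F/G^2\to\Sym^2\mathcal R\to0 .
\]
So $\Sym^2F/G^2$ has class $3\Sym^2\mathcal R+\mathcal R\tau$. Therefore
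\begin{gather}
Q=Q_M+\tau\cdot\bigl(V'-2\F'_x-3\Oc(h)\bigr),\label{QJ}\\
Q_M=\Sym^2(W-\F_x)-R\Gamma(\Sym^2\F)+3\Sym^2\F_x .\notag
\end{gather}
Also $L=a-J$, where $a=-c_1(W)$.

\smallskip
\emph{The contribution of $M$.} For $u=(r,\alpha,s)\in H^*(S,\mathbb Q)$, put
\[
\Phi(u)=\int_S\ch(\F(-H/2))\,u\sqrt{\operatorname{td}_S},
\]
a class of rank $\rho=2s-r$. Let $d=-\partial/2$. For the Beauville--Bogomolov form $q$ one has $q(a)=10$ and $q(d)=q(a,d)=-1$. Fujiki's relation $\alpha^6=15q(\alpha)^3$ gives
\[
a^6=15000,\qquad a^5d=-1500,\qquad a^4d^2=-180,\qquad a^3d^3=84 .
\]

Markman's normalization of $\Phi$ is $e^{-d/2}\Phi$. Integrals of its components depend only on Mukai pairings \cite[\S\,2]{Ob}. So, in degrees at most $3$ and against products of divisors,
\[
\Phi(u)\equiv e^{d/2}\bigl(\rho+\theta+\mathsf A\rho\,\mathfrak q+\mathsf B\,\mathfrak q\theta\bigr),\qquad\theta=\Phi_1(u)-\rho d/2 .
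\]
Here $\mathfrak q\alpha^4=q(\alpha)^2$, and $\mathsf A,\mathsf B$ are constants.

For $f=\ch\F_x=\Phi(0,0,1)$ this reads $f_2\equiv2\mathsf A\mathfrak q-d^2/4$ and $f_3\equiv(\mathsf A-\mathsf B)\mathfrak qd-d^3/12$. On $\partial$ we have $d=h$, $a=a'+H/2+h$ and $f_2=-2\pt'-\pt$, so $f_2da^3=93/2$. Also $f_3=[R]/2$, so $f_3a^3=31/2$. It follows that $\mathsf A=-27/8$ and $\mathsf B=-9/8$. With $w=\Phi(1,H/2,1/2)$, which has rank $0$ and $w_1=-a$, we get
\[
f_2a^4=-630,\qquad w_2\equiv-ad/2,\qquad w_3a^3=135 .
\]

Now $\ch W=6f+w$. Further, $\Sym^2\F=\psi^2\F+\Lambda^2\F$, where $\psi^2$ is the Adams operation, and
\[
\ch R\Gamma(\psi^2\F)=4\psi^2(\tfrac92f+w),\qquad R\Gamma(\Lambda^2\F)=24-\Oc_\partial(H).
\]
Let $o=\ch\Oc_\partial(H)$. Then $o_2$ and $o_3$ are the direct images of $H+h$ and $\frac12H^2+Hh+\frac23h^2$. Computing on $\partial$,
\[
o_2a^4=3000,\qquad o_2a^3d=360,\qquad o_3a^3=1098 .
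\]
With $\gamma=c_1(Q_M^\vee)=3a+2d$ we obtain
\begin{gather*}
\ch_2Q_M=\tfrac12a^2-4w_2+o_2,\\
\ch_3Q_M=-56f_3-18w_3-a(5f_2+w_2)+o_3 .
\end{gather*}
Therefore
\[
c_3(Q_M^\vee)a^3=\bigl(\tfrac16\gamma^3-\gamma\ch_2Q_M-2\ch_3Q_M\bigr)a^3=53032-21000-400=31632 .
\]

\emph{The correction along $J$.} On $R$ we have $h^2=-2\pt'$ and $a=a'+h$, and the normal bundle is $\Oc(-2h)+2\Oc$. So, for $j=J|_J$, the class $j^{2+i}$ pushes forward to $(-2h)^i$. From $Q_M|_R=Q'-V'(h)+\Oc+3\Oc(2h)$ we find
\[
c(Q_M^\vee)|_R=1+(3a'+5h)+(18\pt'+14a'h)+128\,\pt'h .
\]

Let $Z$ be the dual of $(V'-2\F'_x-3\Oc(h))(h)$. Then
\[
\ch Z=4+(a'-h)-(\tfrac32\pt'+a'h)+\cdots .
\]
By \eqref{QJ} and Riemann--Roch without denominators, $c(Q^\vee)=c(Q_M^\vee)\,c(Z(-J))/c(Z)$. Hence $c_3-c_3(Q_M^\vee)$ is the direct image from $J$ of
\[
-(26\pt'+52a'h)+(15a'+33h)j-4j^2 .
\]
Against $(a-j)^3$ these three terms give $-1846$, $-2211$ and $-180$. Replacing $a^3$ by $L^3$ in the main term subtracts $128$. So
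\[
I_1=31632-4237-128=27267 .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
A smooth curve outside $\MM^\circ$ carries a $g^4_{19}$, whose Brill--Noether number is $-5$. Curves having a linear series with Brill--Noether number at most $-2$ lie in codimension at least two \cite{EH3}. Moreover $\MM^\circ$ meets the boundary, since it contains $\Gamma$. Together with Theorem \ref{petri} and Corollary \ref{eleven}, this provides an open set $U$ as in Proposition \ref{crit}, and proves (i). Part (ii) is Proposition \ref{scheme}.

By Corollary \ref{formula} and Propositions \ref{crit} and \ref{values},
\[
K^3\cdot[\G_\Gamma]^{\vir}\leq-27\cdot35370<0 .
\]
So some prime divisor of $\MM$ is negative on $\Gamma$. It is not the boundary, and by \eqref{numbers} its closure $D=a\lambda-\sum b_i\delta_i$ satisfies $0<21a<136b_0$.

By \cite[Theorem 1.1 and Corollary 1.2]{FP}, one has $b_1\geq12b_0-a$, and $a/b_0\leq6.9$ implies $b_i\geq b_0$ for $1\le i\leq10$. Hence $D$ has slope $a/b_0<136/21<13/2$. The canonical class of $\Mb_{20}$ is $13\lambda-2\delta_0-3\delta_1-2\sum_{i\geq2}\delta_i$. It is thus the sum of $(2/b_0)D$, an effective boundary class and a positive multiple of $\lambda$, so it is big. Pluricanonical forms extend to a desingularization by \cite{HM}, which proves (iii).
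\end{proof}

\begin{remark}
As a numerical check, take $g=16$, nine sections and $H^2=36$. Then $M$ is a $K3$ surface, $M'$ is empty, and $Q$ has rank two with $c_1^2=36$ and $\ch_2=7$. So $c_2(Q)=11$, the number of such bundles on a general curve of genus $16$ (cf.\ \cite{FV}).
\end{remark}

We end with two questions.

\begin{question}
Does Theorem \ref{petri} hold for tensors of any rank? Lemma \ref{bridge} does not: its proof imposes only five linear conditions on the coefficients $c_n$. An answer would have to compare neighbouring components of the chain.
\end{question}

\begin{question}\label{q18}
Is $\Mb_{18}$ of general type? For nine sections in genus $18$ the analogue of $Q$ has rank zero, so the source of negativity used above disappears. A dimension count suggests using rank three bundles with canonical determinant and seven sections instead. On curves with a triple point on a $K3$ surface of genus $21$, those coming from the surface should depend on eight parameters rather than the expected three. We have not proved the analogue of Theorem \ref{petri} or of Proposition \ref{scheme} for them.
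\end{question}

\end{document}
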